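\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{{\mathbb S^n}}
\newcommand{\Hn}{{\mathbb H^{n+1}}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\capa}{\operatorname{cap}}

\title{Local injectivity of quasiregular mappings in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-constant quasiregular mapping in dimension $n\ge3$ which satisfies $\norm{Df}^n\le KJ_f$ with $K<2-Cn^{-1/3}$ is a local homeomorphism. Here $C$ is an absolute constant. A winding map branches with $K=2$. Thus the optimal constant in the local injectivity theorem of Martio, Rickman, and V\"ais\"al\"a and of Gol'dshtein tends to its conjectured value $2$ as $n\to\infty$.

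We also show that, in high dimensions, branching forces the maximal dilatation to exceed $(5/4)^n$. As a corollary, the local injectivity theorem holds under a bound on the linear dilatation which does not depend on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the least distortion which allows a quasiregular mapping to branch. We first fix the terminology and recall what is known.

Let $\Omega\subset\R^n$ be a domain and $n\ge3$. A continuous mapping $f\in W^{1,n}_{\mathrm{loc}}(\Omega,\R^n)$ is \emph{$K$-quasiregular} if
\[
\norm{Df}^n\le KJ_f
\]
almost everywhere, where $\norm{\cdot}$ is the operator norm. The least such $K\geq 1$ is the \emph{outer dilatation} $K_O(f)$. Write $\ell(Df)$ for the least singular value of $Df$. The \emph{inner dilatation} $K_I(f)$ and the \emph{linear dilatation} $H(f)$ are the least constants for which
\[
J_f\le K_I(f)\,\ell(Df)^n\quad\text{and}\quad \norm{Df}\le H(f)\,\ell(Df)
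\]
almost everywhere. The \emph{maximal dilatation} is $K(f)=\max\{K_I(f),K_O(f)\}$. By linear algebra,
\begin{equation}\label{eq:dil}
K_I(f)\le K_O(f)^{n-1}\quad\text{and}\quad K(f)\le H(f)^{n-1}.
\end{equation}
The \emph{branch set} $B_f$ consists of the points at which $f$ is not a local homeomorphism. We call $f$ \emph{branched} if it is non-constant and $B_f\neq\emptyset$.

By Liouville's theorem, $1$-quasiregular mappings are not branched. Martio, Rickman, and V\"ais\"al\"a \cite{MRV} and Gol'dshtein \cite{Go} showed that this property is stable, that is, the number
\[
\kappa(n)=\inf\{K_O(f)\colon f\text{ is a branched quasiregular mapping in dimension }n\}
\]
is larger than one. Heikkil\"a, Pankka, and Prywes \cite{HPP} extended this theorem to quasiregular curves into products of $k$ Riemannian $n$-manifolds. These proofs use compactness and give no value for the admissible distortion. Its size is a long-standing problem already for mappings, that is, for $k=1$.

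\begin{example}\label{ex:winding}
For $1\le t\le2$, let $w_t\colon\R^n\to\R^n$ be the winding map given in cylindrical coordinates by $(r,\theta,z)\mapsto(r,2\theta,tz)$, where $z\in\R^{n-2}$. It branches on the axis $\{r=0\}$. The singular values of $Dw_t$ are $1,t,\dots,t,2$. Hence $H(w_t)=2$ and
\[
K_I(w_1)=2,\qquad K_O(w_2)=2,\qquad K(w_{\sqrt2})=2^{n/2}.
\]
\end{example}

Thus $\kappa(n)\le2$, and it is conjectured that $\kappa(n)=2$; see Iwaniec and Martin \cite{IM} and the discussion in Kangasniemi and Onninen \cite{KO}. The corresponding statement for the inner dilatation is Martio's conjecture; see Guerra and Prywes \cite{GP} and Tengvall \cite{Te}. The best general lower bound in the literature is due to Rajala \cite{Ra}. It has the form $1+\varepsilon(n)$, where $\varepsilon(n)$ is computable but very small. Sharp bounds are known under additional assumptions. The one closest to this article is the theorem of Kauranen, Luisto, and Tengvall \cite{KLT} that a mapping of $L$-bounded length distortion with $L<\sqrt2$ is a local homeomorphism.

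\subsection{The asymptotically sharp constant}

Our main theorem shows that the conjectured value of $\kappa(n)$ is correct in the limit.

\begin{theorem}\label{thm:outer}
There exists an absolute constant $C$ for which
\[
2-Cn^{-1/3}\le\kappa(n)\le2
\]
for every $n\ge3$. In particular, given $K<2$, every non-constant $K$-quasiregular mapping in a sufficiently high dimension is a local homeomorphism.
\end{theorem}

No regularity is assumed of the mapping or of its branch set. We are not aware of an earlier result showing even that $\liminf_{n\to\infty}\kappa(n)>1$.

The theorem passes to manifolds, and to curves associated to simple forms. Let $M$ be a connected and oriented Riemannian $n$-manifold and let $\omega$ be a closed non-vanishing $n$-form on a Riemannian manifold $N$. As in \cite{HPP}, a continuous map $F\in W^{1,n}_{\mathrm{loc}}(M,N)$ is a \emph{$K$-quasiregular $\omega$-curve} if $(\norm\omega\circ F)\norm{DF}^n\le K\star F^*\omega$ almost everywhere, where $\norm\omega$ is the comass. The form $\omega$ is \emph{simple} if it is, at each point, a wedge product of $n$ covectors. Volume forms are simple.

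\begin{corollary}\label{cor:curves}
Let $\omega$ be simple and $K<2-Cn^{-1/3}$. Then every non-constant $K$-quasiregular $\omega$-curve $M\to N$ is a local embedding.
\end{corollary}

\subsection{Maximal and linear dilatation}

For the maximal dilatation, the threshold grows exponentially with the dimension.

\begin{theorem}\label{thm:maximal}
There exists $n_1\ge3$ such that every branched quasiregular mapping in dimension $n\ge n_1$ satisfies $K(f)>(5/4)^n$.
\end{theorem}

By Example \ref{ex:winding}, the base $5/4$ cannot be replaced by $\sqrt2$. In view of \eqref{eq:dil}, we obtain a dimension-free local injectivity theorem.

\begin{corollary}\label{cor:linear}
There exists an absolute constant $H_0>1$ such that, in every dimension $n\ge3$, a non-constant quasiregular mapping with $H(f)\le H_0$ is a local homeomorphism. For $n\ge n_1$, it suffices that $H(f)\le5/4$.
\end{corollary}

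Here the winding map is not extremal, even asymptotically. In Section \ref{sec:example} we observe that an example of Iwaniec \cite{Iw} yields branched mappings whose linear dilatation is at most an absolute constant $H_1<2$.

\begin{remark}
We do not prove that $\kappa(n)=2$ in any fixed dimension, and our bounds give nothing new in low dimensions. On the other hand, the results above do not follow from Martio's conjecture by comparing dilatations. Through \eqref{eq:dil}, that conjecture gives only $K(f)\ge2$ and the lower bound $2^{1/(n-1)}$ for $K_O(f)$ and $H(f)$, which tends to one.
\end{remark}

\subsection*{Outline of the proofs}

Both theorems follow from one inequality.

\begin{theorem}\label{thm:main}
There exists an absolute constant $C$ with the following property. Let $n\ge3$ and $a,b\ge1$ with $ab\le2$. Let $\beta\ge1$ be such that
\begin{equation}\label{eq:beta}
\sum_{j=1}^n t_j^{2}\le n\beta\quad\text{and}\quad\sum_{j=1}^n t_j^{-2}\le n\beta
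\end{equation}
whenever $t_1,\dots,t_n\in[1/a,b]$ and $t_1\cdots t_n=1$. If there exists a branched quasiregular mapping in dimension $n$ with $K_I\le a^n$ and $K_O\le b^n$, then
\begin{equation}\label{eq:main}
\cosh^2(s/a)\le e^{Cs/\sqrt n}\,\beta\Big(\beta+\frac{b^2}{4}\sinh^2s\Big)
\end{equation}
for every $s\ge n^{-1/3}$.
\end{theorem}

The number $2$ in Theorem \ref{thm:outer} comes from a known topological fact: a self-map of the sphere of degree at least two has Lipschitz constant at least two; see Gromov \cite[Chapter 2]{Gr}. This fact applies directly to mappings of bounded length distortion. A quasiregular mapping, however, has no pointwise control on the size of its derivative. We show that, in high dimensions, concentration of measure gives such control for its harmonic extension to the hyperbolic space $\Hn$.

In Section \ref{sec:reduction} we replace the given mapping by a self-map $f$ of $\Sn$ whose fibers over branch values are single points. The diameter of the fibers is then a Sobolev function which vanishes on a set of codimension at most two. The key step, in Section \ref{sec:fibers}, is that the harmonic extension of such a function has logarithmic gradient at least of order $\sqrt n$ at some point. Seen from that point, the fibers of $f$ have mean diameter $O(n^{-1/2})$.

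In Section \ref{sec:extension} we deduce that $f$ maps spherical caps to sets of exponentially small measure. This gives a lower bound for the norm of the harmonic extension of $f$ and an upper bound for its derivative. In Section \ref{sec:proofs} we apply the topological fact on a hyperbolic sphere of radius $s$.

Conformal barycenters and conformally natural extensions go back to Hersch \cite{He} and Douady and Earle \cite{DE}. For earlier dimension-free estimates in quasiconformal theory, see Anderson, Vamanamurthy, and Vuorinen \cite{AVV}.

\section{Failure of local injectivity below linear dilatation two}\label{sec:example}

The following observation is not used in the other sections. It combines Iwaniec's discovery \cite{Iw} that the linear dilatation is not rank-one convex with convex integration.

\begin{proposition}
There exists $H_1<2$ such that, for each $n\ge3$, there is a branched quasiregular mapping $f\colon B^n\to\R^n$ with $H(f)\le H_1$.
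\end{proposition}

\begin{proof}
Let $L=\operatorname{diag}(\sigma_1,\sigma_2,\sigma_3)=\operatorname{diag}(1,3/2,2)$ and
\[
E=(1,\sqrt{35},\sqrt2)\otimes(1,-\sqrt{35},\sqrt2).
\]
By second order perturbation theory, the singular values of $L+sE$ are
\[
\sigma_i+sE_{ii}+\frac{s^2}{4}\sum_{j\ne i}\Big(\frac{(E_{ij}+E_{ji})^2}{\sigma_i-\sigma_j}+\frac{(E_{ij}-E_{ji})^2}{\sigma_i+\sigma_j}\Big)+O(s^3).
\]
The least and the largest are thus $1+s+12s^2+O(s^3)$ and $2+2s+22s^2+O(s^3)$. Hence we may fix a small $s>0$ and $H_1<2$ so that both matrices $L\pm sE$ have linear dilatation less than $H_1$. Extend $L$ to an $n\times n$ matrix by diagonal entries $3/2$, and extend $E$ by zeros.

Let $\mathcal U$ be the open set of matrices with positive determinant, norm less than $3$, and linear dilatation less than $H_1$. Each matrix in a small compact neighborhood $\mathcal P$ of $\SO(n)L\,\SO(n)$ is the midpoint of a rank-one segment with endpoints in $\mathcal U$.

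In $\Omega=B^n\setminus\{r=0\}$, the map $w=w_{3/2}$ is smooth and $Dw\in\SO(n)L\,\SO(n)$. Interpolation on a fine locally finite triangulation of $\Omega$ gives a piecewise affine map $v$ with $Dv\in\mathcal P$ and $|v-w|<r/2$. By M\"uller and \v Sver\'ak \cite[Theorem 3.1]{MS}, a piecewise affine map whose differential lies in a compact subset of the rank-one convex hull of an open set $\mathcal U$ can be approximated, in the fine $C^0$-topology, by Lipschitz maps with differential in $\mathcal U$ almost everywhere. We obtain such a map $f$ with $|f-w|<r$. It extends to a Lipschitz quasiregular mapping of $B^n$ with $H(f)\le H_1$. Since $|f-w|<|w|$ outside the origin, $f$ has local index two at the origin.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

The letter $C$ denotes an absolute constant, which may change from line to line. Constants denoted by $A$ or $A'$ may depend on the dimension and on the objects under discussion.

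\subsection{Quasiregular mappings}

We use the following facts from Rickman's monograph \cite{Ri}. Let $f$ be a non-constant quasiregular mapping and let $i(x,f)$ be its local index.

\begin{itemize}
\item[(Q1)] The mapping $f$ is discrete, open, and sense-preserving, and $B_f=\{x\colon i(x,f)\ge2\}$. The sets $B_f$ and $fB_f$ have measure zero, $J_f>0$ almost everywhere, and the change of variables formula holds. Local inverses of $f$ are quasiconformal. For a self-map of $\Sn$, the indices in each fiber add up to the degree. See \cite[Chapters I and II]{Ri}.

\item[(Q2)] If $B_f\ne\emptyset$, then $\mathcal H^{n-2}(fB_f)>0$; see \cite[III.5.3]{Ri}.

\item[(Q3)] Let $i=i(x_0,f)$. For $x$ near $x_0$,
\[
A^{-1}|x-x_0|^{(iK_O(f))^{1/(n-1)}}\le|f(x)-f(x_0)|\le A|x-x_0|^{(i/K_I(f))^{1/(n-1)}}.
\]
Moreover, the ratio of the maximum and the minimum of $|f-f(x_0)|$ on the sphere $|x-x_0|=r$ stays bounded as $r\to0$. See \cite[III.4.7 and II.4.3]{Ri}.

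\item[(Q4)] The conformal capacity of a condenser $(U,E)$, with $U$ open and $E\subset U$ compact, satisfies $\capa(fU,fE)\le K_I(f)\capa(U,E)$. If $f$ has multiplicity at most $d$ in $U$, then the modulus of a path family $\Gamma$ in $U$ satisfies $\operatorname{Mod}\Gamma\le dK_O(f)\operatorname{Mod}f\Gamma$. See \cite[II.10.10 and II.2.4]{Ri}.

\item[(Q5)] A locally bounded sequence of $K$-quasiregular mappings has a locally uniformly convergent subsequence. The limit is quasiregular, and $K_I$ and $K_O$ are lower semicontinuous under this convergence. See \cite[III.1.11 and VI.8.6]{Ri}.
\end{itemize}

\subsection{The sphere}

Let $\nu$ be the normalized volume measure of the unit sphere $\Sn\subset\R^{n+1}$. Integrals are taken over $\Sn$ unless limits are shown. The first non-zero eigenvalue of the Laplacian is $n$, so
\begin{equation}\label{eq:poincare}
\int|v|^2\,d\nu-\Big|\int v\,d\nu\Big|^2\le\frac1n\int\norm{Dv}_{\HS}^2\,d\nu
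\end{equation}
for $v\in W^{1,2}(\Sn,\R^m)$, where $\norm{\cdot}_{\HS}$ is the Hilbert--Schmidt norm.

For $\xi\in\Sn$, define $\tau=\tau_\xi\colon\Sn\to[-\infty,\infty]$ by $\tanh\tau(x)=\langle x,\xi\rangle$. In this coordinate, $\Sn\setminus\{\pm\xi\}$ is the cylinder $\R\times\mathbb S^{n-1}$ with the product metric multiplied by $\cosh^{-2}\tau$. Thus the distribution of $\tau$ has density proportional to $\cosh^{-n}$. Let $\Psi(t)=\nu\{\tau\ge t\}$. Since $\cosh(t+r)\ge\cosh t\cosh r$ for $t,r\ge0$, we have
\begin{equation}\label{eq:tail}
\Psi(0)=\tfrac12\quad\text{and}\quad\Psi(t)\le\tfrac12\cosh^{-n}t\quad\text{for }t\ge0.
\end{equation}

\begin{lemma}\label{lem:caps}
Let $f\colon\Sn\to\Sn$ be a non-constant quasiregular mapping and $\alpha\ge K_I(f)^{1/(n-1)}$. Let $t_1<t_2$ and $r$ be real numbers. If $\nu(f\{\tau>t_1\})\le\Psi(r)$, then
\[
\nu(f\{\tau\ge t_2\})\le\Psi\big(r+(t_2-t_1)/\alpha\big).
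\]
\end{lemma}

\begin{proof}
The condenser $(\{\tau>t_1\},\{\tau\ge t_2\})$ has capacity $\omega_{n-1}(t_2-t_1)^{1-n}$, where $\omega_{n-1}$ is the area of $\mathbb S^{n-1}$. The images of its two sets have measures $\Psi(r_1)$ and $\Psi(r_2)$ for some $r\le r_1<r_2<\infty$. Symmetric decreasing rearrangement on the sphere does not increase $\int|\nabla v|^n$; see \cite[Chapter 7]{Ba}. Hence the image condenser has capacity at least $\omega_{n-1}(r_2-r_1)^{1-n}$. Now (Q4) gives $r_2-r_1\ge(t_2-t_1)/\alpha$.
\end{proof}

For completeness, we prove the topological fact mentioned in the introduction.

\begin{lemma}\label{lem:degree}
A smooth map $\varphi\colon\Sn\to\Sn$ with $\norm{D\varphi}<2$ everywhere satisfies $|\deg\varphi|\le1$.
\end{lemma}

\begin{proof}
We may assume that $\varphi$ is surjective. Given $y\in\Sn$, choose $x_y\in\varphi^{-1}(-y)$. Each $x\in\varphi^{-1}(y)$ has distance more than $\pi/2$ from $x_y$, so $\langle x,-x_y\rangle>0$. By compactness, the same inequality holds on the fibers over a neighborhood of $y$. A partition of unity now gives a continuous map $e\colon\Sn\to\R^{n+1}$ with $\langle x,e(\varphi(x))\rangle>0$ for every $x$. Hence $(e/|e|)\circ\varphi$ is homotopic to the identity, and $\deg\varphi=\pm1$.
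\end{proof}

\subsection{Harmonic extension}

We regard $\Sn$ as the boundary of the hyperbolic space $\Hn$ of curvature $-1$. Let $o$ be the center of the ball model. In polar coordinates $(s,\xi)$ about $o$, the metric is $ds^2+\sinh^2s\,d\xi^2$.

For $q=(s,\xi)$, let $\phi_q$ be the M\"obius transformation which translates the coordinate $\tau_\xi$ by $s$. It extends to an isometry of $\Hn$ taking $o$ to $q$. The Poisson extension of $v\in L^1(\Sn,\R^m)$ is
\[
Pv(q)=\int v\circ\phi_q\,d\nu=\int\frac{v(x)\,d\nu(x)}{(\cosh s-\langle x,\xi\rangle\sinh s)^n}.
\]
It is harmonic in $\Hn$, and it has boundary values $v$ if $v$ is continuous. Also $P(v\circ\phi)=(Pv)\circ\phi$ for every M\"obius transformation $\phi$.

If $v\in W^{1,1}$, the derivative of $Pv$ at $o$ in the direction $\xi$ is
\[
n\int v(x)\langle x,\xi\rangle\,d\nu=\int Dv(x)\,\nabla\langle x,\xi\rangle\,d\nu.
\]
Since $|\nabla\langle x,\xi\rangle|\le1$, M\"obius invariance gives, for every $q\in\Hn$,
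\begin{equation}\label{eq:gradP}
\norm{D(Pv)(q)}\le\int\norm{D(v\circ\phi_q)}\,d\nu.
\end{equation}

We identify $\R^n\cup\{\infty\}$ with $\Sn$ by $x\mapsto(2x,|x|^2-1)/(|x|^2+1)$. Then $\tau_\infty(x)=\log|x|$, and $\nu$ is proportional to $(1+|x|^2)^{-n}dx$. In the upper half-space model we have $o=(0,1)$ and
\begin{equation}\label{eq:halfspace}
Pv(y,t)=\int v(y+tz)\,d\nu(z).
\end{equation}
The similarities $z\mapsto y+tz$ act transitively on $\Hn$.

\section{Reduction to totally ramified mappings}\label{sec:reduction}

In Sections \ref{sec:reduction}--\ref{sec:extension} we assume the hypotheses of Theorem \ref{thm:main}. We also assume that $n\ge n_0$, where $n_0\ge15$ is a sufficiently large absolute constant.

The next proposition uses a standard blow-up, compare \cite{GMRV}, and Martio's bound for the local index \cite{Ma}.

\begin{proposition}\label{prop:ramified}
There exists a quasiregular mapping $f\colon\Sn\to\Sn$ of degree $d\ge2$ with $K_I(f)\le a^n$, $K_O(f)\le b^n$, and $f^{-1}(\infty)=\{\infty\}$, which has the following properties.
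\begin{enumerate}
\item Each point of $\Sigma=fB_f$ has exactly one preimage.
\item Let $\delta(y)$ be the Euclidean diameter of $f^{-1}(y)$. For each $y_0\in\Sigma\cap\R^n$ there exists $A$ such that
\[
\delta(y)\le A\big(|y-y_0|^{1/3}+|y-y_0|^2\big)\quad\text{for all }y\in\R^n.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $d\ge2$ be the least local index at a branch point, taken over all branched quasiregular mappings in dimension $n$ with $K_I\le a^n$ and $K_O\le b^n$. Choose such a mapping $h$ with $h(0)=0$ and $i(0,h)=d$. In a small ball about the origin, $h$ vanishes only at $0$ and has multiplicity at most $d$.

Let $L(r)$ and $l(r)$ be the maximum and the minimum of $|h|$ on $|x|=r$. Since $h$ is open, $B^n(l(r))\subset hB^n(r)\subset B^n(L(r))$. Applying (Q4) to the ring $r<|x|<R$ gives, for small $R$,
\[
\log\frac{L(R)}{l(r)}\ge a^{-\frac n{n-1}}\log\frac Rr
\quad\text{and}\quad
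\log\frac{l(R)}{L(r)}\le(db^n)^{\frac1{n-1}}\log\frac Rr.
\]
By (Q3), $L/l$ is bounded near zero. Hence there are $A,p\ge1$ such that the maps $h_r(x)=h(rx)/L(r)$ satisfy
\[
A^{-1}\min\{|x|^p,|x|^{1/p}\}\le|h_r(x)|\le A\max\{|x|^p,|x|^{1/p}\}
\]
whenever $r$ and $r|x|$ are small.

By (Q5), along a sequence $r\to0$ the maps $h_r$ converge locally uniformly to a quasiregular mapping $f\colon\R^n\to\R^n$. The limit satisfies the same two-sided bound, as well as $K_I(f)\le a^n$ and $K_O(f)\le b^n$. In particular, $f$ is proper and $f^{-1}(0)=\{0\}$. Uniform convergence on the unit sphere gives $i(0,f)=d$. Setting $f(\infty)=\infty$, we obtain a self-map of $\Sn$ of degree $d$. It has finite $n$-energy, so it is quasiregular also at $\infty$. By the minimality of $d$, every branch point of $f$ has index $d$. This proves (1).

Let $\gamma=(d/a^n)^{1/(n-1)}$. By (Q3), the set $B_f\cap\R^n$ is a countable union of sets on which $f$ satisfies a H\"older condition with exponent $\gamma$. Thus $\Sigma$ has Hausdorff dimension at most $n/\gamma$, and (Q2) gives $\gamma\le n/(n-2)$. Consequently $d\le(n/(n-2))^{n-1}a^n\le9a^n$, and
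\[
(dK_O(f))^{1/(n-1)}\le(9\cdot2^n)^{1/(n-1)}\le3.
\]

Let $x_0$ be the preimage of $y_0\in\Sigma\cap\R^n$. For $y$ near $y_0$, the whole fiber $f^{-1}(y)$ is near $x_0$. So (Q3) gives $\delta(y)\le A|y-y_0|^{1/3}$ for such $y$. Since $d\ge2$ and $a\le2$, we also have $\gamma\ge1/2$. Applying (Q3) at $\infty$ gives $|x|\le A(1+|f(x)|^2)$ for all $x\in\R^n$. These two estimates prove (2).
\end{proof}

We fix this mapping $f$. Its properties are preserved under pre- and postcomposition with the similarities $z\mapsto y+tz$.

\section{Fibers are small at some scale}\label{sec:fibers}

From now on, derivatives and Jacobians refer to the spherical metric unless stated otherwise. Let $\mu=d^{-1}J_f\,\nu$. By the change of variables formula, $\mu$ is a probability measure and
\begin{equation}\label{eq:mu}
\mu(E)\le\nu(fE)
\end{equation}
for compact sets $E$.

Near each point of $\Sn\setminus\Sigma$, the mapping $f$ has $d$ inverse branches $g_1,\dots,g_d$. Symmetric expressions in them are globally defined. We have $\norm{Dg_i}^n\le a^nJ_{g_i}$. Hence, with $\rho=\max_i\norm{Dg_i}$,
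\begin{equation}\label{eq:rho}
\int\sum_{i=1}^dJ_{g_i}\,d\nu=1\quad\text{and}\quad\norm\rho_{L^2(\nu)}\le\norm\rho_{L^n(\nu)}\le a\le2.
\end{equation}

Let $\eta(y)$ be the diameter of $f^{-1}(y)$ as a subset of $\Sn\subset\R^{n+1}$. In this section we prove the following normalization.

\begin{proposition}\label{prop:fibers}
After pre- and postcomposing $f$ with similarities, we have
\[
\int x\,d\mu(x)=0\ \text{ in }\R^{n+1}\qquad\text{and}\qquad\int\eta^2\,d\nu\le\frac Cn.
\]
\end{proposition}

The right location and scale are provided by a lemma on harmonic functions. Its conclusion does not depend on the constants in its hypothesis. This is what turns the qualitative facts (Q2) and (Q3) into estimates which are uniform in the dimension.

\begin{lemma}\label{lem:harmonic}
Let $u>0$ be harmonic in $\Hn$. Suppose that $\sup_{s\ge0}e^{s/3}u(s,\xi)<\infty$ for all $\xi$ in a set of positive $\mathcal H^{n-2}$-measure. Then $|\nabla u|^2>\frac n{180}u^2$ at some point of $\Hn$.
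\end{lemma}

\begin{proof}
Suppose that $|\nabla u|^2\le\frac n{180}u^2$ everywhere. Then $v=u^{-9}$ satisfies
\[
0\le\Delta v=90u^{-11}|\nabla u|^2\le\tfrac n2v.
\]
The spherical mean $V(s)=\int v(s,\xi)\,d\nu(\xi)$ therefore satisfies
\[
0\le V''+n\coth(s)V'\le\tfrac n2V.
\]
The first inequality gives $V'\ge0$. The second then gives
\[
(V'+nV)'\le\tfrac n2V\le\tfrac12(V'+nV).
\]
Thus $V(s)\le Ae^{s/2}$.

By countable subadditivity, there is a set $E\subset\Sn$ with $\mathcal H^{n-2}(E)>0$ on which the suprema in the hypothesis are uniformly bounded. The set $E$ has positive Hausdorff $(n-2)$-content. So, for $r\le1$, a maximal $r$-separated subset of $E$ has at least $r^{2-n}/A$ points. Hence the $r$-neighborhood $E_r$ of $E$ satisfies $\nu(E_r)\ge r^2/A'$.

Take $r=e^{-s}$. For $\xi\in E_r$, the point $(s,\xi)$ is within hyperbolic distance $1$ of a point $(s,\xi')$ with $\xi'\in E$. Since $\log u$ is Lipschitz, $u(s,\xi)\le Ae^{-s/3}$. It follows that $V(s)\ge e^{3s}e^{-2s}/A'=e^s/A'$. For large $s$, this contradicts the upper bound.
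\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fibers}]
In this proof, $|x|$ is the Euclidean norm of $x\in\R^n$.

\emph{Step 1: normalization.} Since $f$ is open and proper, its fibers vary continuously in the Hausdorff distance. So $\delta$ is continuous in $\R^n$. It vanishes exactly on $\Sigma\cap\R^n$. By Proposition \ref{prop:ramified}, $\delta\in L^1(\nu)$. Thus $u=P\delta$ is a positive harmonic function.

For $y_0\in\Sigma\cap\R^n$, Proposition \ref{prop:ramified} and \eqref{eq:halfspace} give $u(y_0,t)\le At^{1/3}$ for $t\le1$. The ray $s\mapsto(y_0,e^{-s})$ stays at a bounded distance from the unit speed ray from $o$ to $y_0$. By Harnack's inequality and (Q2), Lemma \ref{lem:harmonic} applies to $u$.

Postcomposing $f$ with a similarity, we may assume that the point given by the lemma is $o$. Writing $\bar\delta=u(o)=\int\delta\,d\nu$, we then have
\begin{equation}\label{eq:steep}
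\sqrt{n/180}\;\bar\delta\le|\nabla u(o)|.
\end{equation}

The measure $\mu$ has no atoms. By Hersch's lemma \cite{He,DE}, some M\"obius transformation pushes it to a measure with center of mass $0\in\R^{n+1}$. After a rotation of $\Sn$, this transformation is a similarity. We precompose $f$ with its inverse. This multiplies $\delta$ and $u$ by a constant, so \eqref{eq:steep} is preserved. The first claim of the proposition now holds.

\emph{Step 2: location of the fibers.} The last coordinate of the center of mass is $\int\frac{|x|^2-1}{|x|^2+1}\,d\mu=0$. The integrand is at least $-1$, and it is at least $3/5$ for $|x|\ge2$. Hence $\mu\{|x|\le2\}\ge3/8$. By \eqref{eq:mu}, the fiber $f^{-1}(y)$ meets $\{|x|\le2\}$ for $y$ in a set of $\nu$-measure at least $3/8$. Also $\nu\{\delta>8\bar\delta\}\le1/8$. Set
\[
R=2+8\bar\delta\quad\text{and}\quad m(y)=\max\{|x|\colon f(x)=y\}.
\]
Then $m\le R$ on a set of measure at least $1/4$. By \eqref{eq:tail}, this gives
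\[
\nu(f\{\tau_\infty>\log R\})=\nu\{m>R\}\le\tfrac34\le\Psi(-1).
\]
We apply Lemma \ref{lem:caps} with $\alpha=3$. Since $n\ge15$, we obtain, for $t\ge3$,
\[
\nu\{m\ge Re^t\}\le\Psi(t/3-1)\le\cosh^{-15}(t/3-1)\le Ce^{-5t}.
\]
Consequently
\begin{equation}\label{eq:m}
\int m^4\,d\nu\le CR^4.
\end{equation}

\emph{Step 3: the gradient of $\delta$.} Let $\rho_R$ be the function $\rho$ associated to the mapping $x\mapsto f(Rx)$, whose inverse branches are $g_i/R$. It also satisfies \eqref{eq:rho}. As a map from the sphere into the Euclidean space $\R^n$, each $g_i$ has differential of norm at most $\frac12(R+m^2/R)\rho_R$. Outside $\Sigma$ we have $\delta=\max_{i,j}|g_i-g_j|$. So $\delta$ is locally Sobolev there, and
\[
|\nabla\delta|\le(R+m^2/R)\rho_R.
\]
By \eqref{eq:rho}, \eqref{eq:m}, and the Cauchy--Schwarz inequality, the right side has integral at most $CR$.

For $\varepsilon>0$, the function $(\delta-\varepsilon)_+$ vanishes near $\Sigma\cap\R^n$, and hence belongs to $W^{1,1}(\Sn\setminus\{\infty\})=W^{1,1}(\Sn)$. Letting $\varepsilon\to0$, we conclude that $\delta\in W^{1,1}(\Sn)$ and $\int|\nabla\delta|\,d\nu\le CR$. Now \eqref{eq:steep} and \eqref{eq:gradP} give
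\[
\sqrt n\,\bar\delta\le C(2+8\bar\delta).
\]
For $n\ge n_0$, we may absorb the last term and obtain $\bar\delta\le C/\sqrt n$.

Finally, $\eta\le2\delta$, and $|\nabla\eta|\le2\rho$ outside $\Sigma$. The same truncation shows that $\eta\in W^{1,2}(\Sn)$. By \eqref{eq:poincare} and \eqref{eq:rho},
\[
\int\eta^2\,d\nu\le4\bar\delta^2+\frac{16}n\le\frac Cn.\qedhere
\]
\end{proof}

\section{Estimates for the harmonic extension}\label{sec:extension}

Let $f$ be normalized as in Proposition \ref{prop:fibers}. From now on, points of $\Sn$ are unit vectors in $\R^{n+1}$.

The singular values of $Df$, divided by $J_f^{1/n}$, lie in $[1/a,b]$ and have product one. Thus \eqref{eq:beta} gives, almost everywhere,
\begin{equation}\label{eq:HS}
\norm{Df}_{\HS}^2\le n\beta J_f^{2/n}\quad\text{and}\quad\norm{Dg_i}_{\HS}^2\le n\beta J_{g_i}^{2/n}.
\end{equation}
We first use the smallness of the fibers to bound the degree of $f$ and the $\mu$-measure of caps.

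\begin{lemma}\label{lem:concentration}
We have $d^{2/n}\le\beta e^{C/n}$. Moreover, there exists $0<s_0\le C/\sqrt n$ such that
\[
\mu\{\tau_\xi\ge t\}\le W(t)^{-n}
\]
for all $\xi\in\Sn$ and $t\in\R$, where
\[
W(t)=\cosh\frac{(t-s_0)_+}{\alpha}\quad\text{and}\quad\alpha=a^{n/(n-1)}.
\]
\end{lemma}

\begin{proof}
Let $c=\frac1d\sum_ig_i$ be the center of mass of the fiber in $\R^{n+1}$. For a smooth function $\psi$ and a smooth $(n-1)$-form $\omega$ on $\Sn$, a change of variables and an integration by parts give
\[
\int\Big(\sum_i\psi\circ g_i\Big)d\omega=\int\psi\,f^*d\omega=-\int d\psi\wedge f^*\omega=-\int\sum_id(\psi\circ g_i)\wedge\omega.
\]
Together with \eqref{eq:rho}, this shows that $c\in W^{1,n}(\Sn,\R^{n+1})$ and $Dc=\frac1d\sum_iDg_i$. Furthermore,
\[
\int c\,d\nu=\int x\,d\mu=0\quad\text{and}\quad1-|c|^2=\frac1d\sum_i|g_i-c|^2\le\eta^2.
\]
By Proposition \ref{prop:fibers}, \eqref{eq:poincare}, \eqref{eq:HS}, Jensen's inequality, and \eqref{eq:rho},
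\[
1-\frac Cn\le\int|c|^2\,d\nu\le\frac1n\int\norm{Dc}_{\HS}^2\,d\nu\le\beta\int\frac1d\sum_iJ_{g_i}^{2/n}\,d\nu\le\beta d^{-2/n}.
\]
This proves the first claim.

The function $\langle c,\xi\rangle$ has mean zero and gradient at most $\rho$. So its $L^2$-norm is at most $2/\sqrt n$. If $f(x)=y$, then $\langle x,\xi\rangle\le\langle c(y),\xi\rangle+\eta(y)$. By Chebyshev's inequality,
\[
\nu(f\{\tau_\xi>s_0\})\le\frac C{n\tanh^2s_0}\le\frac12=\Psi(0),
\]
provided that $s_0$ is a sufficiently large absolute multiple of $n^{-1/2}$ and $n\ge n_0$. For $t>s_0$, the second claim now follows from \eqref{eq:mu}, Lemma \ref{lem:caps}, and \eqref{eq:tail}. For $t\le s_0$, it is trivial.
\end{proof}

We are ready to estimate the harmonic extension $\Phi=Pf\colon\Hn\to\R^{n+1}$.

\begin{proposition}\label{prop:extension}
There exists an absolute constant $C_1>0$ such that, with
\[
\Theta(s)=\frac{\beta\,e^{C_1s/\sqrt n}}{\cosh^2(s/a)},
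\]
we have
\[
|\Phi(q)|^2\ge1-\beta\,\Theta(s)\quad\text{and}\quad\norm{D\Phi(q)}^2\le b^2\,\Theta(s)
\]
at every point $q=(s,\xi)$ with $s\ge n^{-1/3}$.
\end{proposition}

\begin{proof}
The mapping $f_q=f\circ\phi_q$ has the same dilatations as $f$, and its mean value is $\Phi(q)$. Let
\[
I=\int J_{f_q}^{2/n}\,d\nu.
\]
Since $|f_q|=1$, inequalities \eqref{eq:poincare} and \eqref{eq:HS} for $f_q$ give $1-|\Phi(q)|^2\le\beta I$. Since $\norm{Df_q}\le bJ_{f_q}^{1/n}$, inequality \eqref{eq:gradP} gives $\norm{D\Phi(q)}^2\le b^2I$. It remains to show that $I\le\Theta(s)$.

Let $\tau=\tau_\xi$ and $\mu_q=d^{-1}J_{f_q}\,\nu$. The map $\phi_q$ pushes $\mu_q$ to $\mu$. Hence, by Lemma \ref{lem:concentration}, $\mu_q\{\tau+s\ge t\}\le W(t)^{-n}$ for all $t$. Define the weight
\[
w=W(\min\{\tau+s,s\}).
\]
Then $1\le w\le e^s$, and $\mu_q\{w^n>\lambda\}\le1/\lambda$ for $\lambda\ge1$. Thus
\[
\int w^n\,d\mu_q\le1+\int_1^{e^{ns}}\frac{d\lambda}\lambda=1+ns.
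\]
By H\"older's inequality, and since $n/(n-2)\le2$,
\begin{equation}\label{eq:holder}
I=\int(w^nJ_{f_q})^{2/n}w^{-2}\,d\nu\le d^{2/n}(1+ns)^{2/n}\Big(\int w^{-4}\,d\nu\Big)^{1/2}.
\end{equation}

Let $\sigma=\min\{s,1\}$. The function $\log\cosh$ is $\sigma$-Lipschitz on $[0,s]$, so $w\ge W(s)e^{-\sigma|\tau|}$. By convexity, \eqref{eq:tail}, and $e^t\le2\cosh t$,
\[
\int(e^{4\sigma|\tau|}-1)\,d\nu\le\sigma\int(e^{4|\tau|}-1)\,d\nu\le64\,\sigma\int_0^\infty\cosh^{4-n}t\,dt\le\frac{Cs}{\sqrt n}.
\]
Therefore $\int w^{-4}\,d\nu\le W(s)^{-4}e^{Cs/\sqrt n}$. Next,
\[
0\le\frac sa-\frac{(s-s_0)_+}\alpha\le s_0+\frac s{n-1}.
\]
The same Lipschitz bound gives
\[
\log W(s)\ge\log\cosh\frac sa-ss_0-\frac s{n-1}\ge\log\cosh\frac sa-\frac{Cs}{\sqrt n}.
\]
Finally, since $s\ge n^{-1/3}$, we have $1/n\le s/\sqrt n$ and
\[
\frac{\log(1+ns)}n\le\frac{4(ns)^{1/4}}n\le\frac{4s}{\sqrt n}.
\]
Inserting these estimates and $d^{2/n}\le\beta e^{C/n}$ into \eqref{eq:holder} gives $I\le\Theta(s)$.
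\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\cosh^2(s/a)\le e^{2s}$, inequality \eqref{eq:main} holds for $n<n_0$ whenever $C\ge2\sqrt{n_0}$. So let $n\ge n_0$, and let $f$, $\Phi$, and $\Theta$ be as in Section \ref{sec:extension}. Suppose that \eqref{eq:main} fails with $C=C_1$ for some $s\ge n^{-1/3}$. This means that
\begin{equation}\label{eq:fails}
\Theta(s)\Big(\beta+\frac{b^2}4\sinh^2s\Big)<1.
\end{equation}

The function $t\mapsto\log(\beta/\Theta(t))$ is convex and vanishes at $t=0$. By \eqref{eq:fails}, it is positive at $t=s$. Hence it increases on $[s,\infty)$, and $\beta\,\Theta(t)<1$ for all $t\ge s$. By Proposition \ref{prop:extension}, $\Phi(t,\xi)\ne0$ for all $t\ge s$ and $\xi\in\Sn$. Since $\Phi$ has continuous boundary values $f$, the smooth map
\[
\varphi\colon\Sn\to\Sn,\qquad\xi\mapsto\frac{\Phi(s,\xi)}{|\Phi(s,\xi)|},
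\]
is homotopic to $f$. Thus it has degree $d\ge2$.

On the other hand, Proposition \ref{prop:extension} and \eqref{eq:fails} give
\[
\norm{D\varphi}^2\le\sinh^2s\,\frac{\norm{D\Phi}^2}{|\Phi|^2}\le\frac{b^2\,\Theta(s)\sinh^2s}{1-\beta\,\Theta(s)}<4.
\]
This contradicts Lemma \ref{lem:degree}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:outer}]
The upper bound is given by Example \ref{ex:winding}. For the lower bound, let $f$ be branched with $K=K_O(f)\le2$. By \eqref{eq:dil}, we may take $a=K^{(n-1)/n}$ and $b=K^{1/n}$ in Theorem \ref{thm:main}.

If $t_1,\dots,t_n\in[1/a,b]$ have product one, then
\[
\sum_j|\log t_j|=2\sum_j(\log t_j)_+\le2\log2.
\]
Since $|t^{\pm2}-1|\le8|\log t|$ on $[1/2,2]$, condition \eqref{eq:beta} holds with $\beta=1+12/n$.

Take $s=n^{-1/6}$. Then $s/\sqrt n=s^4$ and $1/n=s^6$. Since $a\le K$ and $b^2\le1+C/n$, inequality \eqref{eq:main} yields
\[
1+\frac{s^2}{K^2}\le\cosh^2\frac sa\le1+\frac{s^2}4+Cs^4.
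\]
Thus $K^{-2}\le\frac14+Cn^{-1/3}$, and hence $K\ge2-Cn^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
Suppose that a branched mapping in dimension $n$ satisfies $K(f)\le(5/4)^n$. Take $a=b=5/4$. On the interval $[-\log a,\log a]$, the convex functions $e^{\pm2t}$ lie below their chords. Hence \eqref{eq:beta} holds with
\[
\beta=\tfrac12(a^2+a^{-2})=1.10125.
\]
Take $s=5/4$. Then $\cosh^2(s/a)=\cosh^21>2.38$ and $\sinh^2s<2.57$. The latter gives
\[
\beta\Big(\beta+\frac{b^2}4\sinh^2s\Big)<2.32.
\]
So \eqref{eq:main} implies $2.38<2.32\,e^{C/\sqrt n}$, which bounds $n$ by an absolute constant.
\end{proof}

We finish with the corollaries.

\begin{proof}[Proof of Corollary \ref{cor:linear}]
For $n\ge n_1$, the claim follows from Theorem \ref{thm:maximal} and \eqref{eq:dil}. Since $\kappa(n)>1$ by \cite{MRV,Go}, we may choose $H_0\in(1,5/4]$ so that $H_0^{n-1}<\kappa(n)$ for $3\le n<n_1$. By \eqref{eq:dil}, this constant works in all dimensions.
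\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:curves}]
Let $F\colon M\to N$ be the curve. By Theorem \ref{thm:outer}, we may fix $K'$ with $K<K'<\kappa(n)$. Given $x\in M$, take oriented normal coordinates at $x$. Take also normal coordinates at $F(x)$ in which $\omega_{F(x)}$ is a positive multiple of $dy_1\wedge\dots\wedge dy_n$. Let $h$ consist of the first $n$ coordinate functions of $F$.

By the continuity of $F$, $\omega$, and the metrics,
\[
\norm{Dh}^n\le\norm{DF}^n\le K'J_h
\]
almost everywhere in a small coordinate ball about $x$, where the norms are Euclidean. If $h$ is constant in this ball, so is $F$. Otherwise $h$ is a local homeomorphism, and $F$ is an embedding near $x$.

Thus $M$ is the disjoint union of two open sets: the set where $F$ is locally constant and the set where $F$ is a local embedding. Since $M$ is connected and $F$ is non-constant, the first set is empty.
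\end{proof}

\begin{thebibliography}{99}

\bibitem{AVV} G.~D. Anderson, M.~K. Vamanamurthy, and M.~Vuorinen. Dimension-free quasiconformal distortion in $n$-space. \emph{Trans. Amer. Math. Soc.} 297 (1986), 687--706.

\bibitem{Ba} A.~Baernstein II. \emph{Symmetrization in analysis}. Cambridge University Press, 2019.

\bibitem{DE} A.~Douady and C.~J. Earle. Conformally natural extension of homeomorphisms of the circle. \emph{Acta Math.} 157 (1986), 23--48.

\bibitem{Go} V.~M. Gol'dshtein. The behavior of mappings with bounded distortion when the distortion coefficient is close to one. \emph{Sibirsk. Mat. Zh.} 12 (1971), 1250--1258.

\bibitem{Gr} M.~Gromov. \emph{Metric structures for Riemannian and non-Riemannian spaces}. Birkh\"auser, 1999.

\bibitem{GP} A.~Guerra and E.~Prywes. On the optimal conformal capacity of linked curves. arXiv:2305.17015.

\bibitem{GMRV} V.~Ya. Gutlyanski\u{\i}, O.~Martio, V.~I. Ryazanov, and M.~Vuorinen. Infinitesimal geometry of quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. Math.} 25 (2000), 101--130.

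\bibitem{HPP} S.~Heikkil\"a, P.~Pankka, and E.~Prywes. Quasiregular curves of small distortion in product manifolds. \emph{J. Geom. Anal.} 33 (2023).

\bibitem{He} J.~Hersch. Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes. \emph{C. R. Acad. Sci. Paris S\'er. A} 270 (1970), 1645--1648.

\bibitem{Iw} T.~Iwaniec. The failure of lower semicontinuity for the linear dilatation. \emph{Bull. London Math. Soc.} 30 (1998), 55--61.

\bibitem{IM} T.~Iwaniec and G.~Martin. \emph{Geometric function theory and non-linear analysis}. Oxford University Press, 2001.

\bibitem{KO} I.~Kangasniemi and J.~Onninen. Linear distortion and rescaling for quasiregular values. arXiv:2404.02073.

\bibitem{KLT} A.~Kauranen, R.~Luisto, and V.~Tengvall. On BLD-mappings with small distortion. arXiv:1909.08860.

\bibitem{Ma} O.~Martio. A capacity inequality for quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. Ser. A I} 474 (1970).

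\bibitem{MRV} O.~Martio, S.~Rickman, and J.~V\"ais\"al\"a. Topological and metric properties of quasiregular mappings. \emph{Ann. Acad. Sci. Fenn. Ser. A I} 488 (1971).

\bibitem{MS} S.~M\"uller and V.~\v Sver\'ak. Convex integration for Lipschitz mappings and counterexamples to regularity. \emph{Ann. of Math.} 157 (2003), 715--742.

\bibitem{Ra} K.~Rajala. The local homeomorphism property of spatial quasiregular mappings with distortion close to one. \emph{Geom. Funct. Anal.} 15 (2005), 1100--1127.

\bibitem{Ri} S.~Rickman. \emph{Quasiregular mappings}. Springer-Verlag, 1993.

\bibitem{Te} V.~Tengvall. Remarks on Martio's conjecture. \emph{Math. Scand.} 128 (2022), 534--552.

\end{thebibliography}

\end{document}
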